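\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amssymb}

\title[Minimal Lagrangians and quasi-Fuchsian space]{Existence and uniqueness of minimal Lagrangians in complex hyperbolic quasi-Fuchsian manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\RH}{\mathbb{RH}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caQ}{\mathcal{Q}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\QF}{\mathcal{QF}_{\R}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
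\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\g}[2]{\langle{#1},{#2}\rangle}
\newcommand{\II}{\mathrm{I\! I}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\rho$ be a quasi-Fuchsian representation of a closed surface group into $PU(2,1)$ which lies in the same component of quasi-Fuchsian space as the $\R$-Fuchsian representations. We prove that $\rho$ admits exactly one equivariant minimal Lagrangian surface in $\CH^2$, and that this surface has no branch points. In fact $\CH^2/\rho$ contains no other closed minimal Lagrangian surface, of any genus. Consequently the whole component is parametrised by an open subset of the dual of the bundle of cubic differentials over Teichm\"uller space. It carries a mapping class group invariant complex structure, for which Goldman's symplectic form is pseudo-K\"ahler. Such a parametrisation was previously known only for almost $\R$-Fuchsian representations. On every component of quasi-Fuchsian space with Toledo invariant zero, we show that the number of equivariant minimal Lagrangians is constant outside a set of codimension two.
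\end{abstract}

\maketitle

\section{Introduction}

This article uses minimal surfaces to parametrise a whole component of complex hyperbolic quasi-Fuchsian space. Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, with universal cover $\caD$ and Teichm\"uller space $\caT_g$, and let $G=PU(2,1)$. A representation $\rho:\pi_1\Sigma\to G$ is \emph{quasi-Fuchsian} if it is discrete, faithful and convex cocompact \cite{ParP10}. It is \emph{$\R$-Fuchsian} if it also preserves a totally geodesic Lagrangian plane $\RH^2\subset\CH^2$. Up to conjugacy the $\R$-Fuchsian representations form a copy of $\caT_g$. We write $\QF$ for the connected component of the space of quasi-Fuchsian conjugacy classes which contains them. It is an open subset of the representation variety, of dimension $16g-16$.

By a \emph{minimal Lagrangian map} we mean a non-constant, weakly conformal, harmonic map of a connected Riemann surface which pulls the K\"ahler form back to zero. Branch points are allowed. Equivariant maps $\caD\to\CH^2$ are counted up to isotopy of $\Sigma$. Loftin \& McIntosh \cite[Cor.~4.1]{LofM19} showed that the equivariant minimal Lagrangian \emph{immersions} correspond to pairs $(\Sigma_c,\xi)$, where $c\in\caT_g$ and
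\[
\xi\in H^1(\Sigma_c,K^{-2})\simeq H^0(\Sigma_c,K^3)^*
\]
is the extension class of a Higgs bundle. These pairs form a holomorphic vector bundle $\caV(0,0)$ over $\caT_g$. Let $R$ denote the map which assigns to each equivariant surface its representation. In \cite{LofM19} the use of this construction to study quasi-Fuchsian representations is put forward as a central open problem. Our first theorem does this for all of $\QF$.

\begin{thm}\label{thm:main}
Every $\rho\in\QF$ admits exactly one $\rho$-equivariant minimal Lagrangian map $f:\caD\to\CH^2$, and $f$ is an immersion. The set $R^{-1}(\QF)$ is an open neighbourhood of the zero section of $\caV(0,0)$, and $R$ maps it onto $\QF$ by a real analytic diffeomorphism which is equivariant for the mapping class group.
\end{thm}

This is the counterpart for $PU(2,1)$ of the parametrisation of the $SL(3,\R)$ Hitchin component by Labourie and Loftin \cite{Lab07,Lof}. The earlier results in this direction \cite{LofM13}, \cite[Thm~4.3]{LofM19} begin with an immersion whose second fundamental form is small, and conclude that its representation is quasi-Fuchsian and that it is unique. These are the \emph{almost $\R$-Fuchsian} representations. Theorem \ref{thm:main} begins with the representation and has no smallness hypothesis.

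For a general quasi-Fuchsian representation much less was known. Goldman \& Wentworth \cite{GolW} produce a branched minimal surface, which need not be Lagrangian. When the Toledo invariant is zero, Biswas, Guin \& Kumar \cite{BisGK} have recently shown that branching occurs only in codimension two, and that almost every quasi-Fuchsian representation has finitely many minimal surfaces. There was also a reason to doubt uniqueness, since a quasi-Fuchsian $3$-manifold can contain many minimal surfaces \cite{And,HuaW}.

We deduce Theorem \ref{thm:main} from a count which does not require discreteness. Let $\caR^*$ be the space of conjugacy classes of irreducible representations with Toledo invariant zero. Fix a hyperbolic metric on $\Sigma$, with length function $\ell_0$, and let $\ell_\rho(\delta)$ be the translation length of $\rho(\delta)$. Define $\caP\subset\caR^*$ to be the open set of points which have a neighbourhood on which, for some $\varepsilon>0$,
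\begin{equation}\label{eq:P}
\ell_\rho(\delta)\geq\varepsilon\,\ell_0(\delta)\quad\text{for all simple closed curves }\delta.
\end{equation}
It contains every quasi-Fuchsian representation of Toledo invariant zero. Related conditions on simple closed curves are studied in \cite{Rem}.

\begin{thm}\label{thm:count}
For each connected component $\Omega$ of $\caP$ there are an integer $N\geq0$ and a closed set $Z\subset\Omega$, of Hausdorff codimension at least two, with the following properties.
\begin{enumerate}
\item Each $\rho\in\Omega\setminus Z$ admits exactly $N$ equivariant minimal Lagrangian maps, and all of them are immersions.
\item If $N\geq1$ then every $\rho\in\Omega$ admits an equivariant minimal Lagrangian map.
\item If $N\leq1$ then $Z$ is empty.
\end{enumerate}
For the component which contains $\QF$ we have $N=1$.
\end{thm}

Some hypothesis on $\rho$ is needed, because there are representations with infinitely many equivariant minimal Lagrangian immersions (Remark \ref{rem:infinite}). Thus $\caV(0,0)$ does not parametrise the whole Toledo invariant zero component, as anticipated in \cite[Remark~4.1]{LofM19}.

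The proof occupies \S\S\ref{sec:lift}--\ref{sec:count}. Minimal Lagrangian immersions are strictly stable \cite{Oh}, and so they persist under small deformations \cite{Lee,LotP}. As in Labourie's work \cite{Lab17}, one would like to combine this with properness. The obstacle is that branch points can form. We therefore enlarge $\caV(0,0)$ to a manifold $\caL$ in which the branched surfaces form a complex hypersurface. Its image has real codimension two, so the number of solutions is constant away from it. The main point is that $R$ is at least two-to-one near a generic branched surface. Since the count is one at an $\R$-Fuchsian representation, no branch point can ever form. The computation behind this uses the forced Jacobi fields of a branch point (cf.\ \cite{BohT}), and is similar in spirit to Shevchishin's second order analysis of cuspidal pseudoholomorphic curves \cite{She}.

In \S\ref{sec:embedded} and \S\ref{sec:closed} we prove a much stronger form of uniqueness, with no restriction on the genus or the homotopy class.

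\begin{thm}\label{thm:closed}
Let $\rho\in\QF$, let $M=\CH^2/\rho$, and let $f:\Sigma\to M$ be the immersion given by Theorem \ref{thm:main}. Then the Legendrian lift of $f$ to the unit circle bundle of $\Lambda^2T'M$ is an embedding. Every minimal Lagrangian map from a closed surface into $M$ is the composite of $f$ with a branched covering of $\Sigma$.
\end{thm}

So $M$ contains exactly one closed minimal Lagrangian surface. Non-orientable surfaces are included by passing to their double covers. The proof follows a hypothetical second surface back to an $\R$-Fuchsian manifold, where it cannot exist. A continuity method of this kind was introduced by Y.-I.~Lee \cite{Lee}, who used it to represent a homology class of a compact negative K\"ahler--Einstein surface by unions of branched minimal Lagrangians as the metric varies. That is an existence result, and it does not exclude branching or count solutions. For uniqueness we must prevent the second surface from merging with $f$, and this is why the lift has to be embedded. We prove embeddedness by comparing the action of a double point with its Maslov index. The use of the Maslov index here is inspired by the uniqueness theorem of Thomas \& Yau \cite{ThoY} and its K\"ahler--Einstein version \cite{Ima}. Those theorems compare two Lagrangians which are already known to be equivalent in Floer theory.

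Finally, in \S\ref{sec:Goldman} we describe the geometry which $\QF$ inherits.

\begin{cor}\label{cor:Kahler}
The space $\QF$ has a mapping class group invariant complex structure. There is an equivariant holomorphic submersion $\QF\to\caT_g$, of which the $\R$-Fuchsian locus is a holomorphic section. Goldman's symplectic form, with a suitable sign, is the K\"ahler form of a pseudo-K\"ahler metric on $\QF$ of complex signature $(5g-5,3g-3)$.
\end{cor}

The fact that Goldman's form has type $(1,1)$ on spaces of minimal surfaces is due to Collier, Toulisse \& Wentworth \cite{ColTW} and, for the rank two Hitchin components, to El Emam \& Sagman \cite{ElES}. What Theorem \ref{thm:main} adds is that this structure descends to all of $\QF$.

Three questions remain open here. We do not know whether $f$ itself is always embedded, or whether $M$ can contain an incompressible minimal surface which is not Lagrangian. Nor do we compute $N$ on any other component of $\caP$.

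\section{Minimal Lagrangians and their Legendrian lifts.}\label{sec:lift}

This section fixes notation and records the linearised equation on which everything else depends.

\subsection{The lift.}
Give $\CH^2$ the metric $\g{\,}{\,}$ of holomorphic sectional curvature $-4$, with complex structure $J$ and K\"ahler form $\omega=\g{J\cdot}{\cdot}$. We identify $T\CH^2$ with the holomorphic tangent bundle $T'\CH^2$. Let $Y$ be the unit circle bundle of $\Lambda^2T'\CH^2$. Let $\vartheta$ be its connexion form, so that $\nabla\sigma=i(\sigma^*\vartheta)\sigma$ for a unit section $\sigma$. The Ricci form is $-6\omega$, and therefore
\begin{equation}\label{eq:dtheta}
d\vartheta=6\omega.
\end{equation}
We use the same notation on quotients of $\CH^2$.

An oriented Lagrangian plane, with oriented orthonormal basis $e_1,e_2$, determines the point $e_1\wedge e_2\in Y$. So a Lagrangian immersion $f$ of an oriented surface has a lift $\hat f$ to $Y$. Reversing the orientation replaces $\hat f$ by $-\hat f$. The cubic form
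\[
C(a,b,c)=\g{\II(a,b)}{J\,df(c)}
\]
is symmetric, and hence $\hat f^*\vartheta=\sum_j\g{\nabla e_j}{Je_j}=\g{\tr\II}{J\,df}$. Thus $f$ is minimal precisely when $\hat f$ is horizontal, i.e., Legendrian \cite{Bry}.

Now let $f$ be a minimal Lagrangian map and put $V=f^{-1}T'\CH^2$. As in \cite[\S2]{LofM19}, the two components of $\partial f$ are holomorphic sections $\Phi_1$ of $KV$ and $\Phi_2$ of $KV^*$. If $u_j=|\Phi_j(\partial/\partial z)|$ then $f^*\omega=\frac i2(u_1^2-u_2^2)dz\wedge d\bar z$. So $u_1=u_2$, and both sections vanish exactly on the branch divisor $D$. Where $f_x=\lambda e_1$ and $f_y=\lambda e_2$ we have
\[
\Phi_1=\tfrac\lambda2(e_1-ie_2)dz,\qquad \Phi_2(e_1)=\tfrac\lambda2dz,\qquad \Phi_2(e_2)=-\tfrac{i\lambda}2dz,
\]
which gives
\begin{equation}\label{eq:wedge}
\Phi_1\wedge v=i\,\Phi_2(v)\,\hat f\qquad(v\in V).
\end{equation}
This shows that $\hat f$ extends smoothly over the branch points, as a parallel unit section of $\det V$.

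The form $C$ is the real part of a fixed non-zero multiple of the holomorphic cubic differential $\caQ=\Phi_2(\nabla\Phi_1)$. By \eqref{eq:wedge}, $\caQ$ vanishes on $2D$. We call a simple branch point an \emph{ordinary cusp} if $\caQ$ vanishes there to order exactly two.

Suppose that $f:\caD\to\CH^2$ is equivariant. The induced metric $\gamma$ has curvature $\kappa_\gamma\leq-1$ away from $D$, so the Gauss--Bonnet formula gives
\begin{equation}\label{eq:area}
0<\Area_\gamma(\Sigma)\leq2\pi(2g-2-\deg D).
\end{equation}
The representation has Toledo invariant zero because $f^*\omega=0$. It is reductive by \cite{Cor}, and hence irreducible by \cite[Remark~2.4]{LofM19}.

\subsection{The linearised equation.}
We write $\Delta=\tr_\gamma\Hess$. The next lemma is a form of Oh's stability theorem \cite{Oh} which allows for branch points.

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item Let $f_t=\exp_f(t^kW+O(t^{k+1}))$, $k\geq1$, be a smooth family of minimal Lagrangian immersions, and let $\hat W$ be the corresponding variation of $\hat f$. Then $h=\frac16\vartheta(\hat W)$ satisfies
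\begin{equation}\label{eq:linear}
dh=\g{W}{J\,df},\qquad\Delta h=6h.
\end{equation}
In particular the normal part of $W$ is $J\nabla h$, and $W$ determines $h$ locally.
\item Let $f$ be an equivariant minimal Lagrangian map. Suppose that $\Delta h=6h$ on $\Sigma\setminus D$ and that $dh$ is bounded with respect to a smooth metric on $\Sigma$. Then $h=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Linearise $\hat f_t^*\vartheta=0$ using Cartan's formula and \eqref{eq:dtheta}. This gives $dh+\omega(W,df)=0$, which is the first equation. Next, $\hat f_t$ is the unit vector along $df_t(e_1)\wedge df_t(e_2)$, so
\[
\vartheta(\hat W)=\sum_j\g{\nabla_{e_j}W}{Je_j}.
\]
The normal part $J\nabla h$ of $W$ contributes $\Delta h$. The tangential part contributes a trace of $C$, which is zero.

In (2) the function $h$ is bounded, since $dh$ is. The Hodge star on $1$-forms is conformally invariant, so the integral of $h\,{\star dh}$ over a coordinate circle of radius $r$ about a branch point is $O(r)$. Integration by parts gives $\int(|dh|^2_\gamma+6h^2)\,v_\gamma=0$, where $v_\gamma$ is the area form.
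\end{proof}

\section{The moduli space of branched minimal Lagrangians.}\label{sec:moduli}

An irreducible representation into $G$ has trivial centraliser. Indeed, by Schur's lemma a non-trivial centralising element has order three, and its fixed set in $\CH^2$ would be an invariant point or complex line. So $\caR^*$ is a real analytic manifold of dimension $16g-16$ \cite{Gol}, over which we can choose representatives locally analytically.

For each complex structure $j$ on $\Sigma$ and each $\rho\in\caR^*$ there is a unique equivariant harmonic map \cite{Cor}. The non-abelian Hodge correspondence is real analytic even when $j$ varies. That is, the harmonic map depends analytically on $(j,\rho)$ \cite{Sle}, and the representation depends analytically on the complex structure and the stable Higgs bundle \cite{ColTW}. Define the closed set
\[
\caL=\{(c,\rho)\in\caT_g\times\caR^*:\text{the harmonic map is a minimal Lagrangian map}\}.
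\]
Let $R:\caL\to\caR^*$ be the projection, and let $\caB\subset\caL$ be the subset where $D\neq0$.

\begin{thm}\label{thm:L}
The set $\caL$ is a real analytic submanifold, and it has a natural complex structure of complex dimension $8g-8$. The subset $\caB$ is a complex hypersurface, with complement $\caV(0,0)$. The maps whose only branch point is an ordinary cusp are dense in $\caB$.
\end{thm}

\begin{proof}
By a \emph{triple} $(\Sigma_c,V,s)$ we mean the following data: a marked Riemann surface; a rank two holomorphic bundle $V$ with a holomorphic trivialisation $\sigma$ of $\det V$; and a non-zero $s\in H^0(KV)$ whose zero divisor $D$ has degree less than $2g-2$. By \eqref{eq:area}, each point of $\caL$ gives a triple, with $s=\Phi_1$ and $\sigma=\hat f$.

Conversely, given a triple, put $\Phi_1=s$ and define $\Phi_2$ by $s\wedge v=i\Phi_2(v)\sigma$. This produces an extension
\begin{equation}\label{eq:ext}
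0\to K^{-1}(D)\stackrel{\Phi_1}{\to}V\stackrel{\Phi_2}{\to}K(-D)\to0 .
\end{equation}
We apply \cite[Thm~2.3]{LofM19} with $D_1=D_2=D$, which is permitted by the comment following its proof. It shows that the Higgs bundle $(V\oplus1,\Phi)$ is stable, and yields $\rho\in\caR^*$ and a weakly conformal harmonic map $f$. The function $w=\log(u_2^2/u_1^2)=-\log|\sigma|^2$ is smooth on $\Sigma$. Since $\det V$ has curvature $6if^*\omega$,
\[
w_{z\bar z}=3(u_2^2-u_1^2)=3u_1^2(e^w-1).
\]
Multiplying by $w$ and integrating shows that $w=0$. So $f$ is Lagrangian, and $\sigma=\hat f$ by \eqref{eq:wedge}. Thus $\caL$ is in bijection with the isomorphism classes of triples.

Let $\caA$ be the Atiyah sheaf of $(V,\sigma)$, which is an extension of $K^{-1}$ by the trace-free endomorphisms $\End_0V$. Deformations of a triple are governed by the hypercohomology of the complex $\caA\to KV$ given by the infinitesimal action on $s$. On $\End_0V$ this map is evaluation on $s$, and it is surjective away from $D$. Hence $H^1(\End_0V)\to H^1(KV)$ is onto, and $\mathbb H^2=0$. The kernel of evaluation is $K^{-2}(2D)$, which has negative degree, and $H^0(K^{-1})=0$. Hence $\mathbb H^0=0$, and for the same reason a triple has no automorphisms. So each triple has a smooth universal Kuranishi family, of dimension
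\[
\chi(KV)-\chi(\End_0V)-\chi(K^{-1})=(2g-2)+(3g-3)+(3g-3)=8g-8 .
\]
The bound on $\deg D$ is an open condition, so these families make the set of triples a complex manifold. Its map to $\caT_g\times\caR^*$ is real analytic. It is an embedding because the triple is recovered from the harmonic map, both continuously and to first order, by the formulas $V=f^{-1}T'\CH^2$, $s=\Phi_1$, $\sigma=\hat f$. (The parallel section $\hat f$ is determined by its value at one unbranched point.)

The universal section $s$ is a section of a rank two bundle over the universal curve, and that curve has dimension $8g-7$. So every component of its zero set has dimension at least $8g-9$. The zero set projects onto $\caB$ by a finite map. On the other hand, the triples with $\deg D=d$ are parametrised by $c$, $D$ and the class $\xi\in H^1(K^{-2}(2D))$ of \eqref{eq:ext}. They form a family of dimension
\[
(3g-3)+d+(5g-5-2d)=8g-8-d.
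\]
Therefore $\caB$ is a hypersurface, in which the stratum $d=1$ is dense. The stratum $d=0$ is $\caV(0,0)$.

Finally, fix $c$ and a point $p$, take $D=p$, and let $\xi$ vary. As a section of $K^3(-2p)$, the differential $\caQ(\xi)$ is the second fundamental form of the sub-bundle in \eqref{eq:ext}. So $\xi$ is the Dolbeault class of minus its adjoint (cf.\ \cite[Thm~3.1]{LofM19}). In other words $\xi=H_\xi(\caQ(\xi))$, where
\[
H_\xi:H^0(K^3(-2p))\to H^1(K^{-2}(2p))
\]
is the conjugate linear Hodge isomorphism defined by the metrics on the two line bundles. It depends continuously on $\xi$, so $\caQ(t\xi)/t\to H_0^{-1}\xi$ as $t\to0$ in $\R$. By Riemann--Roch, $p$ is not a base point of $K^3(-2p)$. Hence the value of $\caQ(\xi)$ in the fibre of $K^3(-2p)$ at $p$ is a real analytic function of $\xi$ which is not identically zero. It is therefore non-zero on a dense set.
\end{proof}

We now compute the kernel of $dR$. We identify a real vector field on $\Sigma$ with its $(1,0)$ part.

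\begin{lem}\label{lem:kernel}
Let $(j_t,\rho_t,f_t)$ represent a smooth curve in $\caL$ with $\rho_t=\rho_0+O(t^2)$, and put $f=f_0$. Then $\dot f=df(v)$ for a vector field $v$ on $\Sigma\setminus D$. Near $D$ the field $v$ is the sum of a smooth field and a meromorphic field with poles bounded by $D$. Taking the principal part of $v$ identifies $\ker dR$ with $\C^{\deg D}$. In particular, $R$ is a local diffeomorphism on $\caL\setminus\caB$.
\end{lem}

\begin{proof}
The field $\dot f$ is smooth and equivariant. So the function $h$ in \eqref{eq:linear} descends to $\Sigma\setminus D$ and has bounded differential. By Lemma \ref{lem:linear} it vanishes, and $\dot f=df(v)$.

Since each $f_t$ is conformal, $\partial_tj_t|_{t=0}$ is the Lie derivative $L_vj_0$ on $\Sigma\setminus D$. So $\bar\partial v$ extends smoothly over $D$. Near a branch point of order $m$, the field $v$ therefore differs from a smooth field by one which is holomorphic on the punctured disc. Since $|v|=O(|z|^{-m})$, the pole has order at most $m$. The tangent vector to the curve is $([\bar\partial v],0)$, up to a constant factor, where $[\bar\partial v]\in H^1(K^{-1})=T_c\caT_g$. This class depends only on the principal part of $v$. It determines that principal part because $H^0(K^{-1}(D))=0$.

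Conversely, take any $v$ of the stated form. Then $L_vj_0$, $df(v)$ and $d\hat f(v)$ extend smoothly over $D$, and they define a first order variation of $(j_0,f,\hat f)$ with $\rho$ fixed. Away from $D$ it is a reparametrisation. So it satisfies the linearisations of the harmonic map equation, of \eqref{eq:wedge} and of $\nabla\hat f=0$ away from $D$, and hence everywhere. It therefore gives a first order deformation of the triple, whose Higgs bundle has constant monodromy to first order. This is a tangent vector to the Kuranishi family, it lies in $\ker dR$, and it has the given principal part.
\end{proof}

At an ordinary cusp these infinitesimal deformations are obstructed at the next order.

\begin{lem}\label{lem:second}
Suppose that the only branch point of $x\in\caB$ is an ordinary cusp. Then no smooth curve $x(t)$ in $\caL$ with $x(0)=x$ and $\dot x(0)\neq0$ satisfies $R(x(t))=R(x)+O(t^3)$.
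\end{lem}

\begin{proof}
Suppose there is such a curve, and represent it by $(j_t,\rho_t,f_t)$ with $\rho_t=\rho_0+O(t^3)$. Then both $\dot f$ and $\ddot f=\nabla_t\partial_tf_t|_{t=0}$ are smooth and equivariant. Let $z$ be a coordinate centred at the cusp $p$. By Lemma \ref{lem:kernel},
\[
\dot f=df(v),\qquad v=\Bigl(\frac az+O(1)\Bigr)\frac{\partial}{\partial z},\qquad a\neq0.
\]
Let $\varphi_t$ be the local flow of $v$ on $\Sigma\setminus\{p\}$. The minimal Lagrangian immersions $f_t\circ\varphi_{-t}$ are defined on any relatively compact subset for small $t$, and their first variation is zero. Their second variation is the equivariant field
\[
W=\ddot f-2\nabla_v\dot f+\nabla_v(df(v))=\ddot f-\nabla_v(df(v)).
\]
Lemma \ref{lem:linear}(1), with $k=2$, gives a function $h$ on $\Sigma\setminus\{p\}$ for which $\Delta h=6h$ and
\[
dh=\g{\ddot f}{J\,df}-C(v,v,\cdot\,).
\]
The first term on the right is $O(|z|)$. Since the cusp is ordinary, $C=\Re\bigl((bz^2+O(z^3))dz^3\bigr)$ with $b\neq0$. Therefore
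\[
dh=-\Re(a^2b\,dz)+O(|z|).
\]
So $dh$ is bounded and is not zero. This contradicts Lemma \ref{lem:linear}(2).
\end{proof}

\section{Counting equivariant minimal Lagrangians.}\label{sec:count}

The results of the previous section show that $R$ behaves like a branched covering wherever it is proper.

\begin{prop}\label{prop:cover}
Let $A\subset\caL$ be open, let $U\subset\caR^*$ be open and connected, and suppose that $R$ restricts to a proper map $A\to U$. Then $Z=R(A\cap\caB)$ is closed in $U$ and has Hausdorff codimension at least two. Over $U\setminus Z$ the map is a covering with a finite number $N$ of sheets. Moreover:
\begin{enumerate}
\item if $A\neq\emptyset$ then $N\geq1$ and $R(A)=U$;
\item if $Z\neq\emptyset$ then $N\geq2$.
\end{enumerate}
\end{prop}

\begin{proof}
The set $Z$ is closed by properness, and it has codimension at least two by Theorem \ref{thm:L}. So $U\setminus Z$ is dense and connected. Over it $R$ is a proper local diffeomorphism, and hence a finite covering.

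Every non-empty open subset of $A$ contains a point outside $\caB$, near which $R$ is an open map. Hence
\begin{equation}\label{eq:dense}
A\setminus R^{-1}(Z)\text{ is dense in }A.
\end{equation}
So $N\geq1$ when $A\neq\emptyset$. In that case $R(A)$ is closed and dense in $U$, which proves (1).

Suppose $Z\neq\emptyset$. By Theorem \ref{thm:L} there is a point $x\in A\cap\caB$ whose only branch point is an ordinary cusp. By Lemma \ref{lem:kernel} the kernel of $dR_x$ has real dimension two. So there are coordinates $(y,w)\in\R^{16g-18}\times\R^2$, centred at $x$ and at $R(x)$, in which
\[
R(y,w)=(y,\psi(y,w)),\qquad\psi(0,w)=q(w)+O(|w|^3),
\]
where $q:\R^2\to\R^2$ is homogeneous quadratic. Lemma \ref{lem:second}, applied to the curves $(0,tw)$, shows that $q(w)\neq0$ for $w\neq0$. So $x$ is isolated in its fibre, and the local degree of $R$ at $x$ is the winding number of $q$ around the unit circle. This is even, because $q(-w)=q(w)$.

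It follows that every point of $U\setminus Z$ close to $R(x)$ has an even number of preimages in a fixed small ball about $x$. By \eqref{eq:dense} this number is positive for some such point. Therefore $N\geq2$.
\end{proof}

\begin{lem}\label{lem:proper}
The set $\caP$ contains all quasi-Fuchsian representations of Toledo invariant zero, and the map $R:R^{-1}(\caP)\to\caP$ is proper.
\end{lem}

\begin{proof}
A reducible quasi-Fuchsian representation preserves a complex line and acts cocompactly on it, so its Toledo invariant is $\pm(2g-2)$. Hence those of Toledo invariant zero lie in $\caR^*$. Their orbit maps are quasi-isometric embeddings, with constants which are uniform on a neighbourhood in $\caR^*$ \cite[\S5]{GuiW}. This gives \eqref{eq:P}.

On a compact subset of $\caP$ the inequality \eqref{eq:P} holds with a single $\varepsilon$. Let $(c,\rho)\in\caL$ lie over this subset. In the induced metric every loop in the class $\delta$ has length at least $\ell_\rho(\delta)$. By \eqref{eq:area}, the extremal length of each simple closed curve satisfies
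\[
\Ext_c(\delta)\geq\frac{\varepsilon^2\ell_0(\delta)^2}{4\pi(g-1)}\geq\varepsilon'\Ext_{c_0}(\delta).
\]
Here $c_0$ is a base point of $\caT_g$. The second inequality holds because $\ell_0^2/\Ext_{c_0}$ extends to a positive continuous function on the compact space of projective measured laminations. Kerckhoff's formula \cite{Ker} now bounds the Teichm\"uller distance from $c_0$ to $c$. Since $\caL$ is closed in $\caT_g\times\caR^*$, the map is proper.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:count}]
Apply Proposition \ref{prop:cover} with $U=\Omega$ and $A=R^{-1}(\Omega)$. This gives parts (1)--(3) of Theorem \ref{thm:count}.

Let $\rho_0$ be $\R$-Fuchsian. The square of the distance from $\RH^2$ is strictly convex away from $\RH^2$. By the maximum principle,
\begin{equation}\label{eq:Fuchsian}
\text{every closed branched minimal surface in $\CH^2/\rho_0$ lies in $\RH^2/\rho_0$.}
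\end{equation}
So a $\rho_0$-equivariant minimal Lagrangian map descends to a weakly conformal homotopy equivalence $\Sigma\to\RH^2/\rho_0$, and this must be a conformal diffeomorphism. Thus $R^{-1}(\rho_0)$ is a single point, which is not in $\caB$. Hence $N=1$ on the component $\Omega$ which contains $\QF$.

By part (3), $Z$ is empty. So $R$ is a bijective real analytic local diffeomorphism from $R^{-1}(\Omega)\subset\caV(0,0)$ onto $\Omega$. Theorem \ref{thm:main} follows by restricting to $\QF$, since $R$ is equivariant and the zero section corresponds to the $\R$-Fuchsian representations.
\end{proof}

\begin{rem}\label{rem:infinite}
The map $R$ has infinite fibres elsewhere on $\caV(0,0)$. Let $V$ be the stable bundle of an irreducible $SU(2)$ representation for which some non-separating simple closed curve $\delta$ has holonomy other than $\pm1$. By Riemann--Roch there is a non-zero $s\in H^0(KV)$, and $\deg D<2g-2$ by stability. As $t\to0$ the representation of the triple $(\Sigma_c,V,ts)$ tends to the unitary representation of $V\oplus1$. So $\rho(\delta)$ is regular elliptic for small $t$. This is an open condition, so it also holds at some $(c,\rho)\in\caV(0,0)$.

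Let $T$ be the Dehn twist about $\delta$. There are $n_k\to\infty$ with $\rho(\delta)^{n_k}\to1$, and then $T^{n_k}\rho\to\rho$. Since $R$ is a local diffeomorphism at $(c,\rho)$, there are $c_k\to c$ with $(c_k,T^{n_k}\rho)\in\caV(0,0)$. The points $(T^{-n_k}c_k,\rho)$ leave every compact set and all lie over $\rho$.
\end{rem}

\section{The Legendrian lift is embedded.}\label{sec:embedded}

For this section and the next, fix a smooth path $\rho_t$, $0\leq t\leq1$, in $\QF$ with $\rho_0$ $\R$-Fuchsian. Put $M_t=\CH^2/\rho_t$. Theorem \ref{thm:main} provides a smooth family of minimal Lagrangian immersions $f_t:\Sigma\to M_t$, each of which is a homotopy equivalence.

\begin{thm}\label{thm:embedded}
For every $t$ and all distinct $x,y\in\Sigma$ we have $\hat f_t(x)\neq\pm\hat f_t(y)$.
\end{thm}

We will count, in two ways, the double points at which this first fails. Minimality gives the count one sign and Morse theory gives it the other. For the Morse theory we need to move the problem into $T^*\Sigma$, with its canonical $1$-form $p\,dq$ and symplectic form $-d(p\,dq)$.

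\begin{lem}\label{lem:cotangent}
There are smooth families of compact deformation retracts $M_t'\subset M_t$, of sections $\sigma_t:M_t'\to Y$, and of symplectic embeddings $\iota_t:M_t'\to T^*\Sigma$, such that:
\begin{enumerate}
\item every closed branched minimal surface in $M_t$ lies in the interior of $M_t'$;
\item $\hat f_t=e^{i\phi_t}\,\sigma_t\circ f_t$ for a smooth family of functions $\phi_t:\Sigma\to\R$;
\item $\sigma_t^*\vartheta+6\,\iota_t^*(p\,dq)$ is exact;
\item $\iota_0\circ f_0$ is the zero section.
\end{enumerate}
\end{lem}

\begin{proof}
Adjoining the quotient of the domain of discontinuity to $M_t$ gives a compact manifold $\bar M_t$ which is locally modelled on the closed ball. These form a smooth family by the Ehresmann--Thurston principle. (A nearby structure on $\bar M_t$ is still complete in the interior, so it is the quotient by its holonomy.) Choose a smooth family of defining functions $r_t\geq0$ for the boundary. For $t=0$ we may take
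\[
r_0=\frac{1-|z_1|^2-|z_2|^2}{|1-z_1^2-z_2^2|}=\frac1{\cosh2d},
\]
where $d$ is the distance from $\RH^2$.

Locally $-\log r_t$ differs from $-\log(1-|z|^2)=2\log\cosh d(0,z)$ by a function which is smooth up to the boundary. In the complex hyperbolic metric the gradient and Hessian of such a function tend to zero at the boundary. So $|\nabla\log r_t|\to2$ there, and the eigenvalues of $\Hess(-\log r_t)$ tend to $0,2,2,4$. Near the boundary, therefore, $-\log r_t$ is strictly subharmonic on minimal surfaces. Thus (1) holds for $M_t'=\{r_t\geq\varepsilon\}$ when $\varepsilon$ is small.

With $d^c=i(\bar\partial-\partial)$ we have $\omega=-\frac14dd^c\log(1-|z|^2)$. So the closed form $\omega+\frac14dd^c\log r_t$ is smooth on $\bar M_t$, and it vanishes for $t=0$. It is exact, because its integral over $f_t$ is zero. Choose a smooth family of primitives $b_t$ on $\bar M_t$ with $b_0=0$, and put
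\[
\lambda_t=-\tfrac14d^c\log r_t+b_t,\qquad d\lambda_t=\omega.
\]
Since $f_t$ is a homotopy equivalence, we can add closed forms to $b_t$ so that $f_t^*\lambda_t$ is exact. The connexion $\vartheta-6\lambda_t$ on $Y$ is flat by \eqref{eq:dtheta}. Its holonomy along $f_t$ is trivial, because $\hat f_t^*(\vartheta-6\lambda_t)$ is exact. So it has a parallel section $\sigma_t$, for which $\sigma_t^*\vartheta=6\lambda_t$. The phase of $\hat f_t$ relative to $\sigma_t$ has differential $-6f_t^*\lambda_t$, which proves (2).

Near the boundary the Liouville field of $\lambda_t$ is $-\frac14\nabla\log r_t+o(1)$. So for small $\varepsilon$ the pairs $(M_t',\lambda_t)$ form a smooth family of Liouville domains. By \cite[Prop.~11.8]{CieE} their completions are identified with that of $M_0'$ by a smooth family of exact symplectomorphisms, beginning at the identity.

For $t=0$ the Liouville field is $\frac14\nabla\log\cosh2d$. Its backward flow fixes $f_0(\Sigma)$, and carries any compact subset of the completion into a Weinstein neighbourhood of $f_0(\Sigma)$. Follow this flow by the Weinstein chart, and then by the fibre dilation of $T^*\Sigma$ which restores the symplectic form. The result is an exact symplectic embedding of that compact set, which takes $f_0$ to the zero section. Composing with the identifications above gives $\iota_t$, and proves (3) and (4).
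\end{proof}

A \emph{double point} of $f_t$ is an ordered pair $(x,y)$ with $x\neq y$ and $f_t(x)=f_t(y)$. As $t$ ranges over $[0,1]$ these form a compact set, since the $f_t$ are immersions. The \emph{action} of a double point is
\[
a(x,y)=\phi_t(x)-\phi_t(y).
\]
Theorem \ref{thm:embedded} asserts that no action lies in $\pi\Z$.

At a double point there is a unitary basis in which the tangent plane at $y$ is $\R^2$ and the tangent plane at $x$ is $e^{i\theta_1}\R\oplus e^{i\theta_2}\R$, with $\theta_j\in[0,\pi)$. Then $\theta_1+\theta_2\equiv a\bmod\pi$. The double point is transverse when both angles are positive, and its \emph{Maslov index} is then the integer
\begin{equation}\label{eq:maslov}
\mu(x,y)=\frac{\theta_1+\theta_2-\phi_t(x)+\phi_t(y)}{\pi}.
\end{equation}
The same definition applies to any nearby Lagrangian immersion, using its phase relative to $\sigma_t$. Up to a universal sign, $(-1)^\mu$ is the intersection sign of the two oriented sheets.

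Define the \emph{multiplicity} of an open and closed set of double points to be the sum of $(-1)^\mu$ over the nearby double points of a small generic Lagrangian perturbation. It is a local intersection number, and so it is preserved under small deformations.

\begin{lem}\label{lem:local}
A double point of $f_t$ with action $k\pi$, $k\in\Z$, is isolated. Its multiplicity is non-zero and has sign $(-1)^{k+1}$.
\end{lem}

\begin{proof}
We have $\theta_1+\theta_2\in\{0,\pi\}$. If the sum is $\pi$ then the double point is transverse and $\mu=1-k$.

Otherwise the two sheets are tangent. They do not have the same germ. For if they did then, by analyticity, $f_t$ would factor through a non-trivial finite covering $\Sigma\to\Sigma_1$. The map $\pi_1\Sigma_1\to\pi_1M_t$ would be an isomorphism on a proper subgroup of finite index. So it would have a non-trivial finite kernel, whereas $\pi_1\Sigma_1$ is torsion free.

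Choose real analytic Darboux coordinates which are unitary at the point and in which the common tangent plane is $\R^2$. The sheets are the graphs of $du_x$ and $du_y$, for functions $u_x$ and $u_y$. Subtracting their minimal surface equations shows that $d(u_x-u_y)$ satisfies a homogeneous linear elliptic system, whose principal part at the origin is the Laplacian. So its leading Taylor term $dP$ is harmonic, where $P$ is a non-zero homogeneous polynomial of degree $m\geq3$. It follows that $P$ is harmonic. Hence $d(u_x-u_y)$ has an isolated zero of index $1-m$.

After a small perturbation, $\theta_j$ is close to $0$ for each positive eigenvalue of $\Hess(u_x-u_y)$ and close to $\pi$ for each negative one. So $\mu=\ind\Hess(u_x-u_y)-k$, and the multiplicity is $(-1)^k(1-m)$.
\end{proof}

\begin{lem}\label{lem:global}
Suppose that for $0\leq t\leq t_1$ no double point of $f_t$ has action in $\pi\Z$. Let $k\in\Z$ and $0<\varepsilon<\pi$, and suppose that $k\pi\pm\varepsilon$ are not actions of $f_{t_1}$. Let $\nu$ be the multiplicity of the set of double points of $f_{t_1}$ with $|a-k\pi|<\varepsilon$. Then $(-1)^k\nu\geq0$.
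\end{lem}

\begin{proof}
Write the form in Lemma \ref{lem:cotangent}(3) as $6\,dw_t$. The function $z_t=\frac16\phi_t+w_t\circ f_t$ satisfies $dz_t=(\iota_tf_t)^*(p\,dq)$. So $(\iota_tf_t,z_t)$ is a Legendrian immersion into $J^1\Sigma=T^*\Sigma\times\R$. At a double point
\[
6\bigl(z_t(x)-z_t(y)\bigr)=a(x,y)\neq0 .
\]
After normalising so that $z_0=0$, we therefore have a Legendrian isotopy of the zero section.

By compactness there is $\varepsilon_1\in(0,\varepsilon)$ such that all actions, for $t\leq t_1$, are more than $\varepsilon_1$ away from $\pi\Z$. Perturb the isotopy slightly near $t_1$ to make the double points at time $t_1$ transverse. The numbers $6(z(x)-z(y))$ and $\phi(x)-\phi(y)$ need no longer be equal. However, both are close to an action of the unperturbed immersion. So they lie in the interior of the same interval
\[
I_l=[\,l\pi+\varepsilon_1,\ (l+1)\pi-\varepsilon_1\,],\qquad l\in\Z .
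\]

We use Chekanov's theorem \cite{Che} (see also \cite{CheN}). It states that a Legendrian isotopy of the zero section is generated by a smooth family of functions $F_t:\Sigma\times\R^n\to\R$, each equal to a non-degenerate quadratic form on $\R^n$ outside a compact set. Consider
\[
\Theta_t(q,\eta,\eta')=6\bigl(F_t(q,\eta)-F_t(q,\eta')\bigr).
\]
Its critical points with non-zero value are the double points $(x,y)$, and the critical value is $6(z_t(x)-z_t(y))$.

A transverse double point is a non-degenerate critical point, of Morse index $n+\mu(x,y)$. This is the standard relation between the Morse and Maslov indices \cite{Vit}, and we recall it to fix the signs. For the usual complex volume form on $T^*\Sigma$, the phase of a sheet which is the graph of $du$ is $\tr\arctan\Hess u-\pi\ind\partial^2_\eta F$, up to a global constant. So \eqref{eq:maslov} becomes
\[
\mu=\ind\Hess(u_x-u_y)+\ind\partial^2_\eta F(x)-\ind\partial^2_\eta F(y)=\ind\Hess\Theta-n.
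\]
The integer $\mu$ is unchanged by a homotopy of the compatible complex structure and the trivialisation of its determinant bundle \cite{Sei}. Our trivialisation $\sigma_t$ is homotopic to the usual one, because both give $f_t$ a real-valued phase and $M_t'$ is homotopy equivalent to $\Sigma$.

The functions $\Theta_t$ differ from a fixed non-degenerate quadratic form by functions which are uniformly bounded together with their derivatives, including the $t$-derivative. So Morse theory applies to them. The ends of $I_l$ are never critical values, and $\Theta_0$ has no critical value in $I_l$. Hence the relative homology of the two sublevel sets at the ends of $I_l$ vanishes for all $t\leq t_1$. That is, the $\Z/2$ Morse complex of $\Theta_{t_1}$ over $I_l$ is acyclic.

Since $0<\theta_1+\theta_2<2\pi$, formula \eqref{eq:maslov} shows that every generator of this complex has $\mu=1-l$ or $\mu=-l$. The differential is therefore an isomorphism from the span of the first kind to the span of the second, and it decreases critical values. It follows that below any level in $I_l$ there are at least as many generators with $\mu=-l$ as with $\mu=1-l$. Above any level the reverse inequality holds.

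Apply the first inequality with $l=k$, below the level $k\pi+\varepsilon$. Apply the second with $l=k-1$, above the level $k\pi-\varepsilon$. In both cases there are at least as many generators with $\mu\equiv k\bmod2$ as with $\mu\equiv k+1\bmod2$. Hence $(-1)^k\nu\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedded}]
The set of $t$ for which some action lies in $\pi\Z$ is closed and does not contain $0$. Suppose that it has a least element $t_*$, and that $f_{t_*}$ has a double point of action $k\pi$. By Lemma \ref{lem:local} there are finitely many such double points, all isolated, and their total multiplicity $\nu$ satisfies $(-1)^k\nu<0$.

The remaining double points form a compact set. So for some $\varepsilon\in(0,\pi)$ none of them has $|a-k\pi|\leq\varepsilon$. For $t_1<t_*$ close to $t_*$, the double points of $f_{t_1}$ with $|a-k\pi|\leq\varepsilon$ then lie near those of action $k\pi$, and they also have multiplicity $\nu$. This contradicts Lemma \ref{lem:global}.
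\end{proof}

\section{Closed minimal Lagrangians of arbitrary genus.}\label{sec:closed}

To prove Theorem \ref{thm:closed} we regard Legendrian lifts as pseudoholomorphic curves. Write a point of $Y$ as $\sigma=e_1\wedge e_2$, for a unitary basis $e_1,e_2$. Let $I_\sigma$ be the conjugate linear map with $e_1\mapsto e_2$ and $e_2\mapsto-e_1$. It depends only on $\sigma$. It is an orthogonal complex structure, whose complex lines are the oriented Lagrangian planes which determine $\sigma$. We regard $I$ as a complex structure on $\ker\vartheta$, and extend it to $Y\times\R$ by pairing the circle direction with $\R$.

By \S\ref{sec:lift}, the lifts of minimal Lagrangian maps are exactly the non-constant horizontal $I$-holomorphic curves in $Y\times\{0\}$. We call a minimal Lagrangian map of a closed surface \emph{simple} if its lift is not multiply covered. Every closed minimal Lagrangian map is a branched cover of a simple one \cite[\S2.5]{McDS}.

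\begin{lem}\label{lem:persist}
Let $u:\Sigma'\to M_{t_0}$ be a simple minimal Lagrangian map of a closed surface. For $t$ close to $t_0$ there are minimal Lagrangian maps $\Sigma'\to M_t$ which converge smoothly to $u$ as $t\to t_0$.
\end{lem}

\begin{proof}
By \eqref{eq:area} the genus of $\Sigma'$ is at least two. The map $u$ defines a point $x$ of the space $\caL$ for the surface $\Sigma'$, with $R(x)=\rho_{t_0}\circ u_*$.

We claim that $x$ is isolated in its fibre. If it is not then, since the fibre is a real analytic set, the curve selection lemma gives a non-constant analytic curve $(j_s,u_s)$ in the fibre with $u_0=u$. By Lemma \ref{lem:kernel}, for every $s$ the field $\partial_su_s$ is tangent to $u_s$ away from the branch points. Integrate this tangent field near an unbranched point. This shows that, for small $s$, the lifts $\hat u_s$ and $\hat u$ agree on a disc up to reparametrisation.

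Since $\hat u$ is simple, unique continuation \cite[\S\S2.4--2.5]{McDS} shows that $\hat u_s$ is the composite of $\hat u$ with a holomorphic map $(\Sigma',j_s)\to(\Sigma',j_0)$. That map is an isomorphism by the Riemann--Hurwitz formula. So the curve $j_s$ stays in one mapping class group orbit in Teichm\"uller space, and must be constant. This contradiction proves the claim.

Let $A_0$ be a small compact neighbourhood of $x$ which meets the fibre only in $x$. Let $U$ be a ball about $R(x)$ which misses $R(\partial A_0)$. Then Proposition \ref{prop:cover}(1) applies to $A=A_0\cap R^{-1}(U)$, and so $R(A)=U$. The ball $U$ contains $\rho_t\circ u_*$ for $t$ near $t_0$. Since $A_0$ can be arbitrarily small, the lemma follows.
\end{proof}

We also need a form of local uniqueness which makes no assumption on the genus or the tangent planes of the competing surface. Put $L_t=\hat f_t(\Sigma)$. By Theorem \ref{thm:embedded}, $L_t$ and $-L_t$ are disjoint embedded surfaces.

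\begin{prop}\label{prop:barrier}
There is $\varepsilon>0$ with the following property, for all $t\in[0,1]$. If the lift of a closed minimal Lagrangian map into $M_t$ lies within distance $\varepsilon$ of $L_t$, then it lies in $L_t$. The same holds for $-L_t$.
\end{prop}

We prove this in Appendix \ref{sec:barrier}.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Choose the path so that $\rho_1=\rho$. The lift is embedded by Theorem \ref{thm:embedded}. Fix $k\geq2$. Let $S$ be the set of $t\in[0,1]$ for which $M_t$ contains a closed minimal Lagrangian map of genus at most $k$ whose image is not contained in $f_t(\Sigma)$. By \eqref{eq:Fuchsian}, $0\notin S$. The set $S$ is open, by Lemma \ref{lem:persist} applied to the underlying simple map.

To see that $S$ is closed, let $t_n\to t$ with $t_n\in S$, and let $u_n$ be corresponding maps. They lie in $M'_{t_n}$, and their areas are bounded by \eqref{eq:area}. We apply Gromov's compactness theorem, in the form which requires only bounded area, bounded genus and convergence of the almost complex structures on a compact set \cite{IvaS}. A subsequence of the lifts $\hat u_n$ converges to a connected nodal $I$-holomorphic curve, and their images converge in the Hausdorff sense.

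The limit is not a point, since a small ball in $M_t$ contains no closed minimal surface. Its non-constant components are horizontal, so they are lifts of minimal Lagrangian maps of genus at most $k$. Suppose that $t\notin S$. Then each of these maps has its image in $f_t(\Sigma)$. On a dense open set it lies locally in a single sheet of $f_t$, so its lift lies in $L_t\cup-L_t$. By connectedness the whole limit lies in one of $\pm L_t$. Proposition \ref{prop:barrier} now shows that $\hat u_n$ lies in $\pm L_{t_n}$ for large $n$. This contradicts the choice of $u_n$.

Hence $S$ is empty, for every $k$. So the lift of any closed minimal Lagrangian map into $M$ is a non-constant holomorphic map to one of the embedded curves $\pm L_1\simeq\Sigma$. Such a map is a branched covering.
\end{proof}

\section{The Goldman form.}\label{sec:Goldman}

\begin{proof}[Proof of Corollary \ref{cor:Kahler}]
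Theorem \ref{thm:main} transports the complex structure, the projection and the zero section of $\caV(0,0)$ to $\QF$. It remains to find the type and signature of Goldman's form on $\caV(0,0)$. The type is a case of the result of \cite{ColTW}. We give a direct calculation, which also yields the signature.

Let $\varpi:\caC\to U$ be the family of curves over a small open set $U\subset\caV(0,0)$, with coordinates $s_j$ on $U$. Let $E=V\oplus1$ be the holomorphic family of Higgs bundles over $\caC$. The harmonic metrics define a Chern connexion $\nabla_E$ over $\caC$. Using a smooth splitting of $T\caC$, extend the Higgs field to a $(1,0)$-form on $\caC$. Locally $\Phi=\varphi\,\alpha$, where $\varphi$ is a holomorphic endomorphism and $\alpha=dz+\sum a_jds_j$.

Put $\Psi=\Phi+\Phi^\dagger$. The connexion $\nabla=\nabla_E+\Psi$ is flat on the fibres of $\varpi$. Goldman's form is therefore a constant multiple of the fibre integral $\omega_G=\varpi_*\tr(R^\nabla\wedge R^\nabla)$. Since $\Psi$ is off-diagonal, the transgression formula reduces to
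\[
\tr(R^\nabla\wedge R^\nabla)=\tr(R^{\nabla_E}\wedge R^{\nabla_E})+d\tr(\Psi\wedge d_E\Psi).
\]
Conformality gives $\tr(\Phi\wedge d_E\Phi)=\tr(\varphi^2)\,\alpha\wedge d\alpha=0$. Hence
\[
\tr(\Psi\wedge d_E\Psi)=(\partial-\bar\partial)\tr(\Phi\wedge\Phi^\dagger)+2\tr(\bar\partial_E\Phi\wedge\Phi^\dagger)+2\tr(\Phi\wedge\partial_E\Phi^\dagger).
\]
The second term on the right contains no $dz$ and the third contains no $d\bar z$, so their fibre integrals vanish. Since $\Area=\frac i2\varpi_*\tr(\Phi\wedge\Phi^\dagger)$, we obtain
\[
\omega_G=\varpi_*\tr(R^{\nabla_E}\wedge R^{\nabla_E})+4i\,\partial\bar\partial\Area .
\]
This has type $(1,1)$. It is non-degenerate because $R$ is a local diffeomorphism, so its signature is constant.

On a fibre of $\caV(0,0)\to\caT_g$, which has dimension $5g-5$, the form $\omega_G$ is the restriction of Hitchin's K\"ahler form \cite{Hit} and is positive. On the zero section the area is constant, and $E=K^{-1}\oplus K\oplus1$ carries the hyperbolic metrics. There $\omega_G=-8\pi^2\varpi_*\bigl(c_1(K)^2\bigr)$, which is a negative multiple of the Weil--Petersson form \cite{Wol}. So the signature is $(5g-5,3g-3)$.
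\end{proof}

\appendix

\section{Local uniqueness of Legendrian lifts.}\label{sec:barrier}

We show that the square of the distance from $L_t$ is subharmonic on all nearby lifts. This adapts the barrier used by Tsai \& Wang \cite{TsaW} for strongly stable submanifolds. We do not need $f_t$ to be strongly stable in their sense, because we are free to stretch the fibres of $Y$.

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
We omit $t$ from the notation. Choose a constant $\Lambda>0$ such that $\kappa_\gamma+6+\Lambda>0$ on $\Sigma$ for all $t$. Give $Y$ the metric $\g{\,}{\,}+\Lambda(\vartheta/6)^2$. Let $\psi$ be the square of the distance from $L$. It is smooth near $L$, because $L$ is embedded.

Let $\caG$ be the bundle of oriented Lagrangian planes of $M$. It fibres over $Y$ with compact fibres. For $\Pi\in\caG$ lying over a point $\sigma$ near $L$, let $\caF(\Pi)$ be the trace of $\Hess\psi$ on the horizontal lift of $\Pi$ at $\sigma$. The projection $Y\to M$ is a Riemannian submersion, so the horizontal lift of a minimal Lagrangian map $u$ is again conformal and harmonic. Away from its branch points we therefore have
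\begin{equation}\label{eq:F}
\Delta(\psi\circ\hat u)=\caF(\Pi_u),
\end{equation}
where $\Pi_u$ is the oriented tangent plane of $u$. Let $L'\subset\caG$ be the surface formed by the oriented tangent planes of $f$. We claim that, over some neighbourhood of $L$, the function $\caF$ is non-negative and vanishes only on $L'$.

At a point of $L$ the form $\Hess\psi$ is twice the squared norm of the normal component. So $\caF(\Pi)>0$ whenever $\Pi$ lies over $L$ and is not in $L'$.

Now let $\Pi\in L'$ be the tangent plane of $f$ at $x$, and work in $\CH^2$. The group $G$ acts transitively on oriented Lagrangian planes. So every vector in $T_\Pi\caG$ is tangent to a curve $\exp(sX)\Pi$, for some $X$ in the Lie algebra. Let $h$ be the function which Lemma \ref{lem:linear} assigns to the family $f_s=\exp(sX)f$. Then
\[
\psi\circ\hat f_s=s^2\bigl(|\nabla h|^2+\Lambda h^2\bigr)+O(s^3)
\]
in $C^2$ near $x$. Using \eqref{eq:F}, Bochner's formula and $\Delta h=6h$, we find
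\[
\caF(\exp(sX)\Pi)=2s^2\bigl(|\Hess h|^2+(\kappa_\gamma+6+\Lambda)|\nabla h|^2+6\Lambda h^2\bigr)(x)+O(s^3).
\]
The coefficient of $s^2$ is non-negative. If it is zero then the normal variation $J\nabla h$ vanishes at $x$ together with its first derivative, and so the curve $\exp(sX)\Pi$ is tangent to $L'$. Thus $\caF$ and $d\caF$ vanish along $L'$, and the Hessian of $\caF$ is positive definite transverse to $L'$.

The claim follows by compactness. Everything depends smoothly on $t\in[0,1]$, so the neighbourhood can be taken to have a uniform radius.

Suppose that the lift of a closed minimal Lagrangian map $u$ lies in this neighbourhood. Integrating \eqref{eq:F} gives $\caF(\Pi_u)\equiv0$. So the tangent planes of $u$ lie in $L'$, and $\hat u$ lies in $L$. Reversing orientations gives the statement for $-L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} M.~T.~Anderson, \emph{Complete minimal hypersurfaces in hyperbolic $n$-manifolds}, Comment. Math. Helv. \textbf{58} (1983), 264--290.

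\bibitem{BisGK} I.~Biswas, S.~Guin \& P.~Kumar, \emph{Ramification and finiteness of equivariant minimal surfaces}, arXiv:2610.29263.

\bibitem{BohT} R.~B\"ohme \& A.~J.~Tromba, \emph{The index theorem for classical minimal surfaces}, Ann. of Math. \textbf{113} (1981), 447--499.

\bibitem{Bry} R.~L.~Bryant, \emph{Minimal Lagrangian submanifolds of K\"ahler--Einstein manifolds}, Lecture Notes in Math. \textbf{1255}, Springer, 1987, 1--12.

\bibitem{Che} Yu.~V.~Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. \textbf{30} (1996), 118--128.

\bibitem{CheN} V.~Chernov \& S.~Nemirovski, \emph{Legendrian links, causality, and the Low conjecture}, Geom. Funct. Anal. \textbf{19} (2010), 1320--1333.

\bibitem{CieE} K.~Cieliebak \& Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. \textbf{59}, 2012.

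\bibitem{ColTW} B.~Collier, J.~Toulisse \& R.~Wentworth, \emph{Higgs bundles, isomonodromic leaves and minimal surfaces}, arXiv:2512.07152.

\bibitem{Cor} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988), 361--382.

\bibitem{ElES} C.~El Emam \& N.~Sagman, \emph{Complex harmonic maps and rank 2 higher Teichm\"uller theory}, arXiv:2506.11746.

\bibitem{Gol} W.~M.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem{GolW} W.~M.~Goldman \& R.~A.~Wentworth, \emph{Energy of twisted harmonic maps of Riemann surfaces}, Contemp. Math. \textbf{432} (2007), 45--61.

\bibitem{GuiW} O.~Guichard \& A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. \textbf{190} (2012), 357--438.

\bibitem{Hit} N.~J.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987), 59--126.

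\bibitem{HuaW} Z.~Huang \& B.~Wang, \emph{Counting minimal surfaces in quasi-Fuchsian three-manifolds}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6063--6083.

\bibitem{Ima} Y.~Imagi, \emph{Generalized Thomas--Yau uniqueness theorems}, arXiv:2012.14647.

\bibitem{IvaS} S.~Ivashkovich \& V.~Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Internat. Math. Res. Notices (2000), no.~22, 1167--1206.

\bibitem{Ker} S.~P.~Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology \textbf{19} (1980), 23--41.

\bibitem{Lab07} F.~Labourie, \emph{Flat projective structures on surfaces and cubic holomorphic differentials}, Pure Appl. Math. Q. \textbf{3} (2007), 1057--1099.

\bibitem{Lab17} F.~Labourie, \emph{Cyclic surfaces and Hitchin components in rank 2}, Ann. of Math. \textbf{185} (2017), 1--58.

\bibitem{Lee} Y.-I.~Lee, \emph{The deformation of Lagrangian minimal surfaces in K\"ahler--Einstein surfaces}, J. Differential Geom. \textbf{50} (1998), 299--330.

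\bibitem{Lof} J.~Loftin, \emph{Affine spheres and convex $\mathbb{RP}^n$-manifolds}, Amer. J. Math. \textbf{123} (2001), 255--274.

\bibitem{LofM13} J.~Loftin \& I.~McIntosh, \emph{Minimal Lagrangian surfaces in $\CH^2$ and representations of surface groups into $SU(2,1)$}, Geom. Dedicata \textbf{162} (2013), 67--93.

\bibitem{LofM19} J.~Loftin \& I.~McIntosh, \emph{Equivariant minimal surfaces in $\CH^2$ and their Higgs bundles}, Asian J. Math. \textbf{23} (2019), 71--106.

\bibitem{LotP} J.~D.~Lotay \& T.~Pacini, \emph{From minimal Lagrangian to $J$-minimal submanifolds: persistence and uniqueness}, arXiv:1704.08226.

\bibitem{McDS} D.~McDuff \& D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. Colloq. Publ. \textbf{52}, 2012.

\bibitem{Oh} Y.-G.~Oh, \emph{Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler manifolds}, Invent. Math. \textbf{101} (1990), 501--519.

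\bibitem{ParP10} J.~R.~Parker \& I.~D.~Platis, \emph{Complex hyperbolic quasi-Fuchsian groups}, in Geometry of Riemann surfaces, London Math. Soc. Lecture Note Ser. \textbf{368}, 2010, 309--355.

\bibitem{Rem} U.~Remfort-Aurat, \emph{Simple-stable representations of surface groups in $PU(2,1)$}, arXiv:2605.28891.

\bibitem{Sei} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000), 103--149.

\bibitem{She} V.~Shevchishin, \emph{Pseudoholomorphic curves and the symplectic isotopy problem}, arXiv:math/0010262.

\bibitem{Sle} I.~Slegers, \emph{Equivariant harmonic maps depend real analytically on the representation}, Manuscripta Math. \textbf{169} (2022), 633--648.

\bibitem{ThoY} R.~P.~Thomas \& S.-T.~Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002), 1075--1113.

\bibitem{TsaW} C.-J.~Tsai \& M.-T.~Wang, \emph{A strong stability condition on minimal submanifolds and its implications}, J. Reine Angew. Math. \textbf{764} (2020), 111--156.

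\bibitem{Vit} C.~Viterbo, \emph{Intersection de sous-vari\'et\'es lagrangiennes, fonctionnelles d'action et indice des syst\`emes hamiltoniens}, Bull. Soc. Math. France \textbf{115} (1987), 361--390.

\bibitem{Wol} S.~A.~Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986), 119--145.

\end{thebibliography}

\end{document}
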